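\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\CNF}{\mathrm{CNF}}
\newcommand{\CSP}{\mathrm{CSP}}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\Con}{\mathrm{Con}}
\newcommand{\MOD}{\mathrm{MOD}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Sg}{\mathrm{Sg}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\X}{\mathcal{X}}

\title{Proof complexity of CSP:\\ bounded depth with modular counting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The problem $\CSP(\A)$ asks whether an input structure maps homomorphically to a fixed finite structure $\A$. By the theorem of Bulatov and Zhuk, it is solvable in $p$-time if $\A$ has a weak near-unanimity polymorphism, and is NP-complete otherwise. Gaysin showed that in the first case the negative instances have $p$-size refutations in any system simulating Extended Resolution and a theory that proves three universal algebra axioms, and later that they have such refutations in the quantified propositional calculus $G$.

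We show that the axioms, the extension rule and the quantifiers can all be removed. For every $\A$ with a weak near-unanimity polymorphism, the negative instances have $p$-size bounded-depth Frege refutations with modular counting connectives, and these can be constructed in $p$-time. In particular, they have $p$-size Frege refutations. Assuming $\mathrm{NP}\neq\mathrm{coNP}$, this confirms a conjecture of Atserias and Ochremiak. It also gives a $p$-time algorithm for $\CSP(\A)$ whose soundness is provable in the theory $V^1$ alone.
\end{abstract}

\section{Introduction}

Let $\A$ be a finite relational structure. An instance of the constraint satisfaction problem $\CSP(\A)$ is a structure $\X$ of the same vocabulary, and the task is to decide if there is a homomorphism from $\X$ to $\A$. Bulatov \cite{Bul} and Zhuk \cite{Z20} proved that this can be done in $p$-time whenever $\A$ has a weak near-unanimity (WNU) polymorphism. We call such $\A$ \emph{tractable}. For all other $\A$ the problem is NP-complete.

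The existence of a homomorphism is expressed by a set of clauses $HOM(\X,\A)$. A refutation of these clauses certifies a negative answer, and it can be checked with no knowledge of universal algebra. One would like to know how weak a proof system can be and still have short refutations for every tractable $\A$.

Atserias and Ochremiak \cite{AO} showed that bounded-depth Frege is too weak: it has $p$-size refutations exactly for the structures of bounded width. They proposed the conjecture that Frege, or Extended Frege (EF), has $p$-size refutations exactly for the $p$-time CSPs. Gaysin \cite{G1} proved the soundness of Zhuk's algorithm in the bounded arithmetic $V^1$ extended by three axiom schemes, which justify the reductions to binary absorbing, central and polynomially complete subuniverses. This gives short refutations in any system simulating both EF and a theory that proves the axioms. Whether EF alone suffices was left as a working hypothesis. In \cite{G2} the axioms were proved in the third-order theory $W^1_1$, which gives $p$-time constructible proofs in the quantified propositional calculus $G$. To our knowledge, this is the best earlier bound for all tractable structures. The bound EF was obtained in \cite{G3} for structures with a Mal'tsev or a generalized majority-minority polymorphism.

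Our main result is that for every tractable $\A$ the negative instances have $p$-time constructible refutations in bounded-depth Frege with connectives for counting modulo primes. If $\A$ has a WNU polymorphism of arity $m$, only the primes $p\leq|A|$ that do not divide $m$ are used. Frege $p$-simulates this system, and therefore so do EF and $G$. The result thus strengthens the propositional upper bounds of \cite{G1,G2,G3}, and it proves the conjecture from \cite{AO} in both forms unless $\mathrm{NP}=\mathrm{coNP}$. By the lower bound in \cite{AO}, counting cannot be dispensed with.

We do not formalize a proof of the dichotomy theorem. Zhuk's structure theory \cite{Z20,Z24} is used outside the proof system, to show that one of a few elementary inferences is always available. The order of these inferences is modelled on Bulatov's algorithm \cite{Bul}: we separate central congruences from non-central ones, solve a quotient instance, and apply Mar\'oti's retraction by polynomials \cite{Mar}. (For a comparison of the two dichotomy proofs on a special class of algebras see \cite{MMMP}.) Two further steps make bounded depth possible. First, we retract until every nontrivial domain is a Mal'tsev algebra with a quotient $\Z_p$. Second, we refute the resulting instances by lifting solutions from these quotients with polynomials of bounded degree.

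Section \ref{sec:prelim} collects the background from universal algebra, CSP theory and proof complexity. In Section \ref{sec:algebra} we state the theorem of Zhuk on which we rely and prove the algebraic lemmas. Section \ref{sec:outline} outlines the construction, and Section \ref{sec:refutations} carries it out. The main theorem and its corollaries are in Section \ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notions from universal algebra}

An operation $\Omega$ of arity $k\geq2$ is a \emph{WNU} if
\[
\Omega(y,x,\dots,x)=\Omega(x,y,x,\dots,x)=\dots=\Omega(x,\dots,x,y).
\]
A \emph{$k$-algebra} is a finite algebra $\D=(D,\Omega)$ whose only basic operation is an idempotent WNU of arity $k$. We call it \emph{special} if $k\geq3$ and, for every $a\in D$, the map $f(z)=\Omega(z,a,\dots,a)$ satisfies $f\circ f=f$. Subalgebras and quotients of special algebras are special. By idempotence, singletons and congruence blocks are subuniverses. The empty set also counts as a subuniverse. We write $\Sg(B)$ for the subuniverse generated by $B$, and $\Delta$, $\nabla$ for the least and the greatest congruence. For a prime $p$ dividing $k-1$, the field $\Z_p$ is regarded as a $k$-algebra with the operation $x_1+\dots+x_k$.

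\begin{lemma}[\cite{MM}]\label{lem:special}
Let $l\geq2$. There is a term $\Omega'$ of arity $k^{l!}$, containing each of its variables exactly once, such that $(D,\Omega')$ is a special $k^{l!}$-algebra for every $k$-algebra $(D,\Omega)$ of size at most $l$.
\end{lemma}
\begin{proof}
Put $\Omega_1=\Omega$ and $\Omega_{j+1}=\Omega(\Omega_j,\dots,\Omega_j)$, with disjoint sets of variables in the $k$ copies of $\Omega_j$. On a tuple with $z$ in one place and $a$ elsewhere, $\Omega_j$ takes the value $f^j(z)$, where $f(z)=\Omega(z,a,\dots,a)$. The $l!$-th power of a self-map of a set of size at most $l$ is idempotent, so $\Omega'=\Omega_{l!}$ works.
\end{proof}

A term $M$ is \emph{Mal'tsev} if $M(x,y,y)=M(y,y,x)=x$. If $\D$ has such a term, every reflexive subuniverse of $\D^2$ is a congruence. An algebra is \emph{abelian} if $t(a,\bar c)=t(a,\bar d)$ implies $t(b,\bar c)=t(b,\bar d)$ for all terms $t$ and all $a,b,\bar c,\bar d$. We need two classical results.

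\begin{theorem}[see \cite{FM}]\label{thm:affine}
If $(D,\Omega)$ is abelian and has a Mal'tsev term, then there are an abelian group $(D,+)$, endomorphisms $\alpha_i$ of this group and $c\in D$ such that $\Omega(x_1,\dots,x_k)=\sum_i\alpha_i(x_i)+c$.
\end{theorem}

\begin{theorem}[\cite{Kan}]\label{thm:sylow}
Given generators of a permutation group and a prime $p$, one can find generators of a Sylow $p$-subgroup in polynomial time.
\end{theorem}

\subsection{CSP basics}

An \emph{instance} $\Theta$ over $k$-algebras consists of a finite set $X$ of variables, a $k$-algebra $\D_x$ for each $x\in X$ (the \emph{domain} of $x$, possibly empty), and a list of constraints. A \emph{constraint} with \emph{scope} $J$, where $\emptyset\neq J\subseteq X$, is a subuniverse $C$ of $\prod_{x\in J}\D_x$. A \emph{solution} is a tuple $a\in\prod_{x\in X}D_x$ with $a|_J\in C$ for all constraints. The solutions form a subuniverse $\Sol(\Theta)$ of the product. We use four constructions.
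\begin{itemize}
\item For subuniverses $D'_x\subseteq D_x$, the \emph{restriction} $\Theta|D'$ has domains $D'_x$ and constraints $C\cap\prod_{x\in J}D'_x$. If only $D_x$ is restricted, to $\{b\}$, we write $\Theta[x=b]$.
\item The \emph{projection} of $\Theta$ onto $W\subseteq X$ has variables $W$ and the constraints $\pr_{J\cap W}C$ with $J\cap W\neq\emptyset$.
\item For a family $\mu$ of congruences $\mu_x$ of $\D_x$, the \emph{quotient} $\Theta/\mu$ has domains $\D_x/\mu_x$. Its constraints are the images of those of $\Theta$.
\item An \emph{endomorphism} of $\Theta$ is a family of maps $e_x:D_x\to D_x$ which, applied coordinatewise, sends every constraint into itself. It need not respect $\Omega$.
\end{itemize}

\begin{theorem}[\cite{Bul,Z20}]\label{thm:dichotomy}
Fix $k,l,r$. There is a polynomial-time algorithm that finds a solution, or reports that there is none, for instances over $k$-algebras of size at most $l$ with scopes of size at most $r$.
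\end{theorem}

This follows from the usual formulation of the dichotomy theorem. Up to isomorphism there are finitely many such algebras, and by idempotence each nonempty one embeds into their product. So all the instances are over one finite language with a WNU polymorphism. A solution is found by fixing the variables one at a time.

\subsection{Consistency properties of an instance}

The following notions are from \cite{Z20}. A relation is \emph{subdirect} if it projects onto the whole domain in each coordinate. An instance is \emph{$1$-consistent} if its constraints are subdirect. A \emph{path} is a sequence $y_0,C_1,y_1,\dots,C_q,y_q$ in which $y_{i-1}$ and $y_i$ lie in the scope of $C_i$. It \emph{connects} $a_0$ and $a_q$ if there are $a_1,\dots,a_{q-1}$ with $(a_{i-1},a_i)\in\pr_{y_{i-1},y_i}C_i$ for all $i$. An instance is
\begin{itemize}
\item \emph{cycle-consistent} if it is $1$-consistent and every path from a variable $x$ to itself connects each $a\in D_x$ with $a$;
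\item \emph{linked} if, for every $x$ occurring in a constraint, any two elements of $D_x$ are connected by some path from $x$ to $x$;
\item \emph{fragmented} if its variables split into two nonempty parts so that each scope lies in one part;
\item \emph{irreducible} if every instance on a subset of its variables, whose constraints are projections of its constraints, is fragmented, is linked, or has a subdirect solution set.
\end{itemize}

A constraint $C'$ is \emph{weaker than or equivalent to} $C$ if its scope is contained in that of $C$ and $C$ implies $C'$. It is \emph{weaker} if moreover $C'$ does not imply $C$. To \emph{weaken} $C$ is to replace it by all weaker constraints. An unsatisfiable instance with nonempty domains is \emph{crucial} if each constraint depends on all its variables and weakening any one constraint makes the instance satisfiable. Any unsatisfiable $1$-consistent instance with nonempty domains can be made crucial by repeatedly dropping dummy variables and weakening constraints.

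\subsection{Frege systems with counting}\label{sec:frege}

The set of clauses $\CNF(\Theta)$ has atoms $P_{x,a}$ for $x\in X$, $a\in D_x$. It consists of the \emph{domain clauses}
\[
\bigvee_{a\in D_x}P_{x,a},\qquad \neg P_{x,a}\vee\neg P_{x,b}\quad(a\neq b),
\]
and a clause $\bigvee_{x\in J}\neg P_{x,a_x}$ for each constraint $C$ with scope $J$ and each $a\in\prod_{x\in J}D_x\setminus C$. A pair of structures $\X,\A$ gives an instance with all domains equal to $A$ and one constraint for each tuple in a relation of $\X$. Its set of clauses is $HOM(\X,\A)$.

Let $\Pi$ be a finite set of primes. The system $F(\Pi)$ is a Frege system extended by connectives $\MOD_{p,j}$ of unbounded arity, for $p\in\Pi$ and $j\in\Z_p$ (see \cite{Kra,BIKPRS}). The formula $\MOD_{p,j}(\Gamma)$ says that the number of true formulas in the list $\Gamma$ is $j$ modulo $p$. The additional axioms are $\MOD_{p,0}(\emptyset)$, $\neg\MOD_{p,j}(\emptyset)$ for $j\neq0$, and
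\[
\MOD_{p,j}(\Gamma,\phi)\leftrightarrow(\MOD_{p,j}(\Gamma)\wedge\neg\phi)\vee(\MOD_{p,j-1}(\Gamma)\wedge\phi).
\]
Depth is measured with $\wedge$ and $\vee$ of unbounded arity. For each fixed depth, Frege $p$-simulates $F(\Pi)$ by means of the counting formulas of \cite{Buss}.

We call derivations \emph{short} if they are computable in polynomial time from the data at hand and their depth is bounded by a constant. The polynomial and the constant may depend on fixed parameters, but not on the instance. Three standard facts will be used.
\begin{description}
\item[(P1)] A substitution instance, by formulas of bounded depth, of a valid Boolean inference of bounded size has a short derivation.
\item[(P2)] Suppose that $\CNF(\Theta')$ has a short refutation. Substitute formulas of bounded depth for its atoms. If the substituted clauses have short derivations from $H$, then $H$ has a short refutation. If they have short derivations from $H\cup\{\psi\}$, then $\neg\psi$ has a short derivation from $H$.
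\item[(P3)] A concatenation of polynomially many derivations, all short with the same polynomial and the same constant, is short.
\end{description}
Fact (P2) is closure under substitution together with the deduction theorem. It increases the depth and the degree of the polynomial, so its applications may be nested only a bounded number of times.

\subsection{Reasoning about polynomials}\label{sec:poly}

Let $p\in\Pi$, let the domains $D_x$ have bounded size, and let maps $\pi_x:D_x\to\Z_p$ be given. Take a polynomial $f$ over $\Z_p$ of bounded degree in variables $u_x$, $x\in X$. Substitute $\sum_a\pi_x(a)P_{x,a}$ for each $u_x$ and expand. Form a list $\Gamma_f$ by taking, for every monomial with coefficient $c\in\{0,\dots,p-1\}$, exactly $c$ copies of the conjunction of its atoms. We write
\[
[f=j]\quad\text{for the formula}\quad\MOD_{p,j}(\Gamma_f).
\]
It has polynomial size and bounded depth. The implication
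\begin{equation}\label{eq:value}
P_{x,a}\to[u_x=\pi_x(a)]
\end{equation}
has a derivation of bounded size from the domain clauses of $x$. The next lemma is a form of the known simulation of bounded-degree Nullstellensatz proofs, cf.\ \cite{BIKPRS}.

\begin{lemma}\label{lem:poly}
Let $E$ be a list of polynomials of degree at most $1$, with common zero set $L\subseteq\Z_p^X$. Let $\Phi$ be a Boolean combination, of bounded size, of equations $f=j$ with $f$ of bounded degree. If $\Phi$ holds at every point of $L$, then the same combination of the formulas $[f=j]$ has a short derivation from $\{[\ell=0]:\ell\in E\}$.
\end{lemma}
\begin{proof}
Say that a list $\Gamma$ has value $j$ if $\MOD_{p,j}(\Gamma)$ holds. The following statements have short proofs, by induction on the length of a list, with (P1) and the axioms used in each step:
\begin{itemize}
\item a list has exactly one value;
\item the value of a concatenation of two lists is the sum of their values;
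\item the list $(\phi\wedge\gamma)_{\gamma\in\Gamma}$ has the value of $\Gamma$ if $\phi$ holds, and the value $0$ otherwise.
\end{itemize}
Hence the list of all pairwise conjunctions from two lists provably has the product of their values. By the second statement, the value is also provably unchanged if we swap two neighbouring entries, replace a conjunction by an equivalent one, or delete $p$ consecutive equal entries. For polynomials of bounded degree this gives short proofs of
\begin{equation}\label{eq:ring}
[f=i]\wedge[g=j]\to[f+g=i+j]\wedge[fg=ij].
\end{equation}
Constant polynomials provably have their own values.

Let $f_1,\dots,f_q$ be the polynomials in $\Phi$. By (P1) it suffices to derive $\neg\bigwedge_i[f_i=j_i]$ for each tuple $(j_1,\dots,j_q)$ that $(f_1,\dots,f_q)$ does not attain on $L$. The polynomial $h=\prod_i\bigl(1-(f_i-j_i)^{p-1}\bigr)$ vanishes on $L$. We can compute an identity
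\[
h=\sum_{\ell\in E}g_\ell\,\ell+\sum_{x\in X}h_x\,(u_x^p-u_x)
\]
with $g_\ell$ and $h_x$ of bounded degree. Indeed, if $L=\emptyset$, then $1$ is a linear combination of $E$. Otherwise bring $E$ to reduced echelon form, use it to eliminate the pivot variables from $h$, and reduce all exponents below $p$. These steps do not raise the degree. The remainder vanishes for all values of the free variables and has all exponents below $p$, so it is the zero polynomial.

By \eqref{eq:ring} and the hypotheses, each summand provably has value $0$. Adding the summands one at a time we get $[h=0]$. On the other hand, by \eqref{eq:ring} the conjunction $\bigwedge_i[f_i=j_i]$ provably implies $[h=1]$.
\end{proof}

\section{Linear congruences and reversible algebras}\label{sec:algebra}

In this section all algebras are nonempty special $k$-algebras.

\subsection{Zhuk's theorem on crucial instances}

We recall the definitions from \cite{Z24}. A coordinate of a relation is \emph{stable} under a congruence $\sigma$ if replacing that entry of a tuple by a $\sigma$-equivalent one never leads out of the relation. A congruence $\sigma\neq\nabla$ of $\D$ is \emph{irreducible} if there is a least subuniverse $\sigma^*$ of $\D^2$ that properly contains $\sigma$ and has both coordinates stable under $\sigma$.

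\begin{definition}[Perfect linear congruence]
An irreducible congruence $\sigma$ of $\D$ is \emph{perfect linear} if there are a prime $p\mid k-1$ and a subuniverse $\zeta$ of $\D\times\D\times\Z_p$ such that $\pr_{1,2}\zeta=\sigma^*$ and, for every $(a,a',b)\in\zeta$, we have $(a,a')\in\sigma$ if and only if $b=0$.
\end{definition}

\begin{definition}[Expanded covering]
An instance $\Upsilon$ is an \emph{expanded covering} of $\Theta$ if there is a map $\kappa$ from the variables of $\Upsilon$ to those of $\Theta$, fixing the common variables, such that $\D_y=\D_{\kappa(y)}$ for all $y$, and each constraint $R(y_1,\dots,y_q)$ of $\Upsilon$ is of one of two kinds:
\begin{enumerate}
\item the variables $\kappa(y_i)$ are distinct, and $R(\kappa(y_1),\dots,\kappa(y_q))$ is weaker than or equivalent to a constraint of $\Theta$;
\item the variables $\kappa(y_i)$ are all equal, and $R$ contains all constant tuples.
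\end{enumerate}
\end{definition}

For a constraint $C$ and a variable $x$ in its scope, $\Con(C,x)$ is the set of pairs $(c_x,c'_x)$, where $c,c'\in C$ agree outside $x$. The constraint is \emph{rectangular} if each of its coordinates $x$ is stable under $\Con(C,x)$. If $C$ is also subdirect, these relations are congruences.

Congruences $\sigma,\sigma'$ of $\D$ are \emph{adjacent} if there is a reflexive bridge between them. This is a subuniverse $\delta$ of $\D^4$ containing the constant tuples, with the first two coordinates stable under $\sigma$ and the last two under $\sigma'$, such that $\pr_{1,2}\delta\supsetneq\sigma$, $\pr_{3,4}\delta\supsetneq\sigma'$, and $(a_1,a_2)\in\sigma\Leftrightarrow(a_3,a_4)\in\sigma'$ on $\delta$. Constraints $C,C'$ are adjacent if $\Con(C,x)$ and $\Con(C',x)$ are adjacent for a common variable $x$. An instance is \emph{connected} if its constraints are rectangular, all $\Con(C,x)$ are irreducible congruences, and the adjacency graph on the constraints is connected. Of this definition we shall use only rectangularity.

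\begin{theorem}[{\cite[Section 3]{Z24}}]\label{thm:zhuk}
Let $\Theta$ be a cycle-consistent instance over special $k$-algebras.
\begin{enumerate}
\item[(a)] If $\Theta$ is irreducible, then all its expanded coverings are cycle-consistent and irreducible.
\item[(b)] If $\Theta$ is irreducible and crucial, then some expanded covering of $\Theta$ has a linked connected subinstance whose solution set is not subdirect.
\item[(c)] If $\Theta$ is linked and connected, then $\Con(C,x)$ is a perfect linear congruence for every constraint $C$ and every variable $x$ in its scope.
\end{enumerate}
\end{theorem}

Part (b) is the main inductive theorem of that section, applied to the trivial reduction $D^{(1)}=D$. That theorem allows one other outcome, in which $\Theta$ is itself connected and has a subdirect solution set. It does not occur here, as $\Theta$ has no solutions.

Let $\rho(\D)$ be the intersection of all perfect linear congruences of $\D$, with $\rho(\D)=\nabla$ if there are none. We write $\Theta/\rho$ for the quotient by the congruences $\rho(\D_x)$. The next lemma plays the part that the theorem on block-minimal instances plays in \cite{Bul}. Its proof follows the way Zhuk applies Theorem \ref{thm:zhuk} in the linear case of his algorithm.

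\begin{lemma}\label{lem:solvable}
If $\Theta$ is cycle-consistent and irreducible, and $\Sol(\Theta/\rho)$ is subdirect, then $\Theta$ has a solution.
\end{lemma}
\begin{proof}
Suppose not, and weaken $\Theta$ to a crucial instance $\Theta'$. It is an expanded covering of $\Theta$, so by Theorem \ref{thm:zhuk}(a) it is cycle-consistent and irreducible. Let $\Upsilon$ be the subinstance given by (b) for $\Theta'$, and let $\kappa$ be the covering map. By (a), $\Upsilon$ is cycle-consistent. By (c) and rectangularity, each coordinate $y$ of each constraint of $\Upsilon$ is stable under a perfect linear congruence, and hence under $\rho(\D_y)$.

Take a variable $y_0$ of $\Upsilon$ and $b\in D_{y_0}$. Since $\Sol(\Theta/\rho)$ is subdirect, there is $a\in\prod_xD_x$ with $a_{\kappa(y_0)}=b$ whose image solves $\Theta/\rho$. We claim that $y\mapsto a_{\kappa(y)}$ solves $\Upsilon$. Constraints of the second kind are clearly satisfied. A constraint $R(y_1,\dots,y_q)$ of the first kind is implied, after renaming by $\kappa$, by a constraint $C$ of $\Theta$. Some $c\in C$ is coordinatewise $\rho$-equivalent to $a$ on the scope of $C$. Then $(c_{\kappa(y_1)},\dots,c_{\kappa(y_q)})\in R$, and stability gives $(a_{\kappa(y_1)},\dots,a_{\kappa(y_q)})\in R$.

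Thus $\Sol(\Upsilon)$ is subdirect, a contradiction.
\end{proof}

\subsection{The inert congruence}

From now on terms are treated as expressions in the symbol $\Omega$, so that we can count the occurrences of a variable.

\begin{definition}[Inert congruence]
A pair $(a,a')$ belongs to $\eta(\D)$ if $t(a,\bar c)=t(a',\bar c)$ for all tuples $\bar c$ from $D$ and all terms $t(y,\bar w)$ in which the number of occurrences of $y$ is divisible by $k-1$.
\end{definition}

This is an equivalence relation. Substituting $\Omega(w'_1,\dots,y,\dots,w'_k)$ for $y$, with new variables $w'_i$, does not change the number of occurrences of $y$. So $\eta(\D)$ is preserved by $\Omega$ in each argument, and is a congruence. We write $\Theta/\eta$ for the quotient by the congruences $\eta(\D_x)$.

\begin{lemma}\label{lem:twocases}
If $|D|>1$ and $\eta(\D)=\Delta$, then $\rho(\D)\neq\Delta$.
\end{lemma}
\begin{proof}
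Suppose that $\rho(\D)=\Delta$. Take a minimal family of perfect linear congruences with intersection $\Delta$. It is nonempty, since $|D|>1$. Let $\sigma$ be one member and $\tau$ the intersection of the others. Then $\sigma\cap\tau=\Delta$ and $\tau\not\subseteq\sigma$.

The subuniverse $\sigma\circ\tau\circ\sigma$ is stable under $\sigma$ and properly contains $\sigma$, so it contains $\sigma^*$. As $\sigma^*$ is stable under $\sigma$, there is a pair $(a,a')\in\tau\cap\sigma^*$ outside $\sigma$. In particular, $a\neq a'$.

Let $\zeta$ and $p$ witness that $\sigma$ is perfect linear. Then $(a,a',b)\in\zeta$ for some $b$, and $(c,c,0)\in\zeta$ for all $c\in D$. If $y$ occurs $N$ times in $t(y,\bar w)$ and $k-1$ divides $N$, then
\[
(t(a,\bar c),\,t(a',\bar c),\,Nb)\in\zeta\quad\text{and}\quad Nb=0.
\]
So $t(a,\bar c)$ and $t(a',\bar c)$ are $\sigma$-equivalent. They are also $\tau$-equivalent, hence equal. Therefore $(a,a')\in\eta(\D)$, a contradiction.
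\end{proof}

\subsection{Reversible algebras}

\begin{definition}[Reversible algebra]
A term $t(z,y_1,\dots,y_q)$ is \emph{balanced} if the number of occurrences of each $y_i$ is divisible by $k-1$. A special algebra $\D$ is \emph{reversible} if $z\mapsto t(z,\bar a)$ is a permutation of $D$ for every balanced term $t$ and every $\bar a\in D^q$.
\end{definition}

Subalgebras of reversible algebras are reversible. Reversibility also survives the passage from $\Omega$ to the term $\Omega'$ of Lemma \ref{lem:special}. Indeed, rewriting a term in $\Omega'$ as a term in $\Omega$ preserves the numbers of occurrences, and $k-1$ divides $k^{l!}-1$. We put
\[
M(x,y,z)=\Omega(x,y,\dots,y,z).
\]
On $\Z_p$ this is the operation $x-y+z$.

\begin{lemma}\label{lem:reversible}
Let $\D$ be reversible.
\begin{enumerate}
\item[(a)] $M$ is a Mal'tsev term of $\D$.
\item[(b)] If the number of occurrences of $z$ in $t(z,\bar y)$ is $1$ modulo $k-1$, then $z\mapsto t(z,\bar a)$ is a permutation for every $\bar a$.
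\item[(c)] If $|D|>1$, then $\D$ has a homomorphism onto $\Z_p$ for some prime $p\mid k-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The term $\Omega(z,y,\dots,y)$ is balanced. So $z\mapsto\Omega(z,a,\dots,a)$ is an idempotent permutation, that is, the identity. Both Mal'tsev identities now follow from the WNU identities.

(b) Put $t_1=t$ and $t_{j+1}(z,\bar y)=t(t_j(z,\bar y),\bar y)$. If $y_i$ occurs $N$ times in $t$, then modulo $k-1$ it occurs $jN$ times in $t_j$. Hence $t_{k-1}$ is balanced. A power of our map is therefore a permutation, and so is the map itself.

(c) Let $\mathbb S$ be a simple quotient of $\D$ with at least two elements. It inherits (a), and it inherits (b) because surjectivity passes to quotients. We show that $\mathbb S$ is abelian. Suppose that $t(a,\bar c)=t(a,\bar d)$, while $v=t(b,\bar c)$ and $v'=t(b,\bar d)$ differ. The subuniverse of $\mathbb S^2$ generated by $\Delta$ and $(v,v')$ is a congruence, so it is $\nabla$. Hence there are unary polynomials $f_i$ of $\mathbb S$ with $f_i(v)=c_i$ and $f_i(v')=d_i$. Put
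\[
h(y,z)=t(y,f_1(z),\dots,f_q(z)),\qquad g(z)=M(z,h(b,z),h(a,z)).
\]
If $z$ occurs $N$ times in $h$, it occurs $1+(k-1)N$ times in $g$. So $g$ is a permutation by (b). However,
\[
g(v)=M(v,v,t(a,\bar c))=t(a,\bar c)=t(a,\bar d)=M(v',v',t(a,\bar d))=g(v'),
\]
a contradiction.

By Theorem \ref{thm:affine}, $\Omega=\sum_i\alpha_i(x_i)+c$ on $\mathbb S$. Idempotence gives $c=0$. By the proof of (a) we have $\Omega(0,\dots,z,\dots,0)=z$, so each $\alpha_i$ is the identity. Every subgroup now defines a congruence, and by simplicity the group is $\Z_p$ for a prime $p$. Idempotence gives $p\mid k-1$.
\end{proof}

The next lemma is a version of Mar\'oti's retraction \cite{Mar}. The idea of taking its parameters from solutions of a quotient instance is used in \cite{Bul}.

\begin{lemma}\label{lem:retraction}
If $\Sol(\Theta/\eta)$ is subdirect, then $\Theta$ has an endomorphism $e$ with $e\circ e=e$ such that $e_x$ is the identity if $\D_x$ is reversible, and $e_x(D_x)\neq D_x$ otherwise. For fixed $k$ and fixed bounds on the sizes of domains and scopes, $e$ can be found in polynomial time.
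\end{lemma}
\begin{proof}
Let $\D_x$ be non-reversible. Choose a balanced term $t$ and $b_1,\dots,b_q\in D_x$ such that $z\mapsto t(z,\bar b)$ is not a permutation. For each $i\leq q$ choose $a^i\in\prod_yD_y$ with $a^i_x=b_i$ whose image solves $\Theta/\eta$. For every variable $y$ put
\[
f_y(z)=t(z,a^1_y,\dots,a^q_y).
\]
Let $C$ be a constraint with scope $J$. There are tuples $c^i\in C$ coordinatewise $\eta$-equivalent to $a^i|_J$. Since $t$ is balanced, we may replace $a^i_y$ by $c^i_y$, one $i$ at a time, without changing $f_y$ for $y\in J$. So $f(c)=t(c,c^1,\dots,c^q)\in C$ for all $c\in C$. Thus $f$ is an endomorphism. It permutes every reversible domain and does not permute $D_x$.

Compose these endomorphisms, one for each non-reversible domain. A composition of self-maps of a finite set is a permutation exactly when all the factors are. So the composition permutes exactly the reversible domains. Let $e$ be its $l!$-th power, where $l$ bounds the sizes of the domains.

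The pair $t,\bar b$ depends only on the algebra $\D_x$ and can be read from a finite table. The tuples $a^i$ are found by Theorem \ref{thm:dichotomy}.
\end{proof}

\section{Outline of the construction}\label{sec:outline}

Refutations are built by induction on the maximal size $l$ of a domain. The induction step has three parts.

Suppose first that all domains of size $l$ have trivial inert congruence. We test each value of each variable by two instances on smaller domains. By Lemma \ref{lem:solvable}, in an unsatisfiable instance these tests always allow us to reduce some domain. The propositional proof contains only the refutations of the failed tests, so Theorem \ref{thm:zhuk} never has to be proved in it.

Suppose next that all domains are reversible. We add the constraints one at a time and derive the linear equations that describe the image of the current solution set in a power of $\Z_p$. The Mal'tsev term moves a hypothetical solution into prescribed blocks of the quotient maps, where the induction hypothesis applies.

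In the general case, the first part lets us reduce the domains until $\Sol(\Theta/\eta)$ is subdirect. Lemma \ref{lem:retraction} then shrinks all non-reversible domains at once. After at most $l$ such rounds the second part applies.

The steps that are repeated polynomially many times in succession keep the same atoms, so (P3) covers them. Substitutions are nested only a bounded number of times.

\section{Short refutations of negative instances}\label{sec:refutations}

\subsection{Arrangements}

Fix $m\geq2$, a bound $r$ on the size of scopes and a bound $l_0$ on the size of domains. Let $\Pi$ be the set of primes $p\leq l_0$ that do not divide $m$. All derivations are in $F(\Pi)$. The letter $k$ ranges over $m,m^2,m^3,\dots$, so every prime $p\leq l_0$ dividing $k-1$ lies in $\Pi$. For $l\leq l_0$ we consider three classes of instances.
\begin{itemize}
\item $\mathsf K(l,k)$ consists of the instances over $k$-algebras of size at most $l$.
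\item $\mathsf N(l,k)$ consists of the instances in $\mathsf K(l,k)$ with special domains in which every domain of size $l$ has $\eta=\Delta$.
\item $\mathsf R(l,k,j)$ consists of the instances in $\mathsf K(l,k)$ with special domains in which every domain of size greater than $j$ is reversible.
\end{itemize}

\begin{definition}[Easy class]
A class of instances is \emph{easy} if there are a constant $d$ and a polynomial-time algorithm that outputs a refutation of $\CNF(\Theta)$ of depth at most $d$ for each unsatisfiable $\Theta$ in the class.
\end{definition}

If a domain is empty, then $\CNF(\Theta)$ contains the empty clause. Every construction below stops as soon as this happens.

\begin{lemma}\label{lem:basic}
Let $\Theta\in\mathsf K(l,k)$.
\begin{enumerate}
\item[(a)] The clauses of $\Theta|D'$ have short derivations from $\CNF(\Theta)$ and the literals $\neg P_{x,a}$ with $a\in D_x\setminus D'_x$. The clauses of a projection of $\Theta$ have short derivations from $\CNF(\Theta)$.
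\item[(b)] If $(\Theta/\mu)[x=b/\mu_x]$ is unsatisfiable and lies in a fixed easy class, then $\neg P_{x,b}$ has a short derivation from $\CNF(\Theta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each clause in (a) follows from the hypotheses about one variable or about the variables of one scope, so (P1) applies. For (b), substitute $\bigvee_{a\in B}P_{y,a}$ for the atom $P_{y,B}$, where $B$ is a block of $\mu_y$. By (P1), each substituted clause follows from $\CNF(\Theta)$ and $P_{x,b}$. Now apply (P2).
\end{proof}

In Sections \ref{sec:consistency}--\ref{sec:retract} we fix $l$ with $2\leq l\leq l_0$ and assume the induction hypothesis
\begin{equation}\label{eq:IH}
\mathsf K(l-1,k)\text{ is easy for every }k.\tag{IH}
\end{equation}

\subsection{Consistency reductions}\label{sec:consistency}

Let $\Theta\in\mathsf N(l,k)$ have nonempty domains, and let $b\in D_x$. Start from $\Theta[x=b]$. As long as some constraint projects onto a proper subset of the current domain of one of its variables, restrict that domain to the projection. The process ends with a $1$-consistent restriction $\Theta|D^{x,b}$, possibly with empty domains. Let $\Theta_{x,b}$ be the projection of $\Theta|D^{x,b}$ onto
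\[
W_{x,b}=\{y:|D^{x,b}_y|<l\}.
\]
Let $G_x$ be the set of all $b\in D_x$ for which both
\begin{equation}\label{eq:tests}
\Theta_{x,b}\qquad\text{and}\qquad(\Theta/\rho)[x=b/\rho(\D_x)]
\end{equation}
are satisfiable. The first test strengthens singleton arc consistency (cf.\ \cite{Koz}) and takes the place of the cycle-consistency and irreducibility checks in Zhuk's algorithm.

\begin{lemma}\label{lem:progress}
If $\Theta$ is unsatisfiable, then $\Sg(G_x)\neq D_x$ for some $x$.
\end{lemma}
\begin{proof}
Suppose that $G_x$ generates $D_x$ for all $x$, so that any subuniverse containing $G_x$ equals $D_x$. We verify the hypotheses of Lemma \ref{lem:solvable}. Note that for $b\in G_x$ all the sets $D^{x,b}_y$ are nonempty, because a variable with an empty domain would lie in $W_{x,b}$. In particular, $D^{x,b}_x=\{b\}$.

\emph{Cycle-consistency.} If $x$ is in the scope of $C$, the subuniverse $\pr_xC$ contains $G_x$. So $\Theta$ is $1$-consistent. Consider a path from $x$ to $x$ and $b\in G_x$. As $\Theta|D^{x,b}$ is $1$-consistent, we can follow the path from $b$ inside the sets $D^{x,b}_y$, and we must end at $b$. The elements that the path connects with themselves form a subuniverse. It contains $G_x$, so it is $D_x$.

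\emph{Irreducibility.} Let $\Theta'$ be an instance on $X'\subseteq X$ whose constraints are projections of constraints of $\Theta$, and suppose that it is neither fragmented nor linked. Consider the graph on the pairs $(y,a)$ with $y\in X'$, $a\in D_y$, in which two pairs are joined if they occur in one tuple of a constraint of $\Theta'$. Since $\Theta'$ is $1$-consistent and not fragmented, every component of the graph meets every set $\{y\}\times D_y$. Since $\Theta'$ is not linked, there are at least two components. So no component contains a whole set $\{y\}\times D_y$.

Take $x\in X'$ and $b\in G_x$, and let $K$ be the component of $(x,b)$. We claim that $\{y\}\times D^{x,b}_y\subseteq K$ for all $y\in X'$. This holds for $y=x$. Suppose that it holds for $y$, and that $y$ and $y'$ share a constraint of $\Theta'$. By the $1$-consistency of $\Theta|D^{x,b}$, every pair $(y',a')$ with $a'\in D^{x,b}_{y'}$ is joined to a pair $(y,a)$ with $a\in D^{x,b}_y$. So the claim holds for $y'$, and as $\Theta'$ is not fragmented, it holds throughout $X'$.

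It follows that $X'\subseteq W_{x,b}$. A solution of $\Theta_{x,b}$ therefore restricts to a solution of $\Theta'$ with value $b$ at $x$. So the subuniverse $\pr_x\Sol(\Theta')$ contains $G_x$ and equals $D_x$. Thus $\Sol(\Theta')$ is subdirect.

\emph{The quotient.} The preimage of $\pr_x\Sol(\Theta/\rho)$ in $D_x$ is a subuniverse containing $G_x$. So $\Sol(\Theta/\rho)$ is subdirect.

By Lemma \ref{lem:solvable}, $\Theta$ has a solution.
\end{proof}

\begin{theorem}\label{thm:N}
Under \eqref{eq:IH}, the class $\mathsf N(l,k)$ is easy for every $k$.
\end{theorem}
\begin{proof}
Let $\Theta\in\mathsf N(l,k)$ be unsatisfiable. Both instances in \eqref{eq:tests} lie in $\mathsf K(l-1,k)$, the first by its definition and the second by Lemma \ref{lem:twocases}. The sets $G_x$ are computable by Theorem \ref{thm:dichotomy}.

For $b\in D_x\setminus G_x$ the literal $\neg P_{x,b}$ has a short derivation from $\CNF(\Theta)$. If the second instance is unsatisfiable, this is Lemma \ref{lem:basic}(b). If the first one is, assume $P_{x,b}$. Following the propagation, we derive by (P1) the literal $\neg P_{y,a}$ for each removed value $a$. Lemma \ref{lem:basic}(a) then gives $\CNF(\Theta_{x,b})$, and we apply \eqref{eq:IH} and (P2).

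By Lemma \ref{lem:progress} there is $x$ with $\Sg(G_x)\neq D_x$. Restrict $D_x$ to $\Sg(G_x)$ and derive the clauses of the restricted instance by Lemma \ref{lem:basic}(a). This instance is unsatisfiable and lies in $\mathsf N(l,k)$, so we can repeat the step. After at most $l|X|$ steps a domain is empty. The whole derivation is short by (P3).
\end{proof}

\subsection{Linear case}\label{sec:linear}

Let $p\leq l$ be a prime dividing $k-1$. Given homomorphisms $\pi_x:\D_x\to\Z_p$, we write $\pi:\prod_xD_x\to\Z_p^X$ for their product. We first lift the image of the solution set by polynomials of bounded degree. The last step of the proof uses the known fact that products in a fixed $p$-group are computed by such polynomials, cf.\ \cite{BST}.

\begin{lemma}\label{lem:section}
Let $\Theta\in\mathsf R(l,k,0)$ be satisfiable. Then $L=\pi(\Sol(\Theta))$ is an affine subspace of $\Z_p^X$. There are a map $s:L\to\Sol(\Theta)$ with $\pi(s(u))=u$ and polynomials $s_{x,a}$ of degree at most $(l-1)(p-1)$ such that, for all $u\in L$,
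\[
s_{x,a}(u)=\begin{cases}1&\text{if }s(u)_x=a,\\0&\text{otherwise.}\end{cases}
\]
These polynomials, and linear equations defining $L$, can be computed in polynomial time.
\end{lemma}
\begin{proof}
The set $\Sol(\Theta)$ is closed under $M$. So $L$ is closed under $u-u'+u''$ and is an affine subspace. Let $V$ be its space of directions.

We can compute solutions $a^0,\dots,a^q$ such that the vectors $\pi(a^i)-\pi(a^0)$, $1\leq i\leq q$, form a basis of $V$. Indeed, a linear equation on $\pi(a)$ can be added to $\Theta$ by means of new variables with domain $\Z_p$, the graphs of the maps $\pi_x$, and equations in at most three variables. So by Theorem \ref{thm:dichotomy} we can look for a solution whose image violates one of the equations of the affine hull found so far. This search succeeds at most $|X|$ times.

Put $h_i(a)=M(a,a^0,a^i)$. By Lemma \ref{lem:reversible}(b), $h_i$ acts in each coordinate $x$ as a permutation of $D_x$. Let $H$ be the group generated by $h_1,\dots,h_q$, viewed as a permutation group on the disjoint union of the domains. Each $g\in H$ is a product of these generators. Hence it maps $\Sol(\Theta)$ into itself, and there is $\tau(g)\in V$ with
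\[
\pi(g(a))=\pi(a)+\tau(g)\quad\text{for all }a.
\]
The map $\tau$ is a homomorphism from $H$ onto the $p$-group $V$. So a Sylow $p$-subgroup $S$ of $H$ is also mapped onto $V$. Compute generators of $S$ by Theorem \ref{thm:sylow}, and choose among them $g_1,\dots,g_q$ whose images form a basis of $V$. Choose polynomials $c_1,\dots,c_q$ of degree at most $1$ such that $u=\pi(a^0)+\sum_ic_i(u)\tau(g_i)$ for $u\in L$. Define
\[
s(u)=g_1^{c_1(u)}\cdots g_q^{c_q(u)}(a^0),
\]
with exponents taken in $\{0,\dots,p-1\}$. Then $s(u)$ is a solution and $\pi(s(u))=u$.

Fix $x$, and for $g\in S$ let $\hat g$ be the permutation matrix over $\Z_p$ of its action on $D_x$. A $p$-group of matrices in characteristic $p$ is unitriangular in a suitable basis. Hence any product of $l$ matrices of the form $\hat g-I$ is zero. For $c\in\{0,\dots,p-1\}$ we have $\hat g_i^{\,c}=I+T_i(c)$, where
\[
T_i(c)=\sum_{j=0}^{p-1}\bigl(1-(c-j)^{p-1}\bigr)(\hat g_i^{\,j}-I).
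\]
In the expansion of $\prod_{i=1}^q\bigl(I+T_i(c_i(u))\bigr)$, all terms with $l$ or more factors $T_i$ vanish. There remain polynomially many terms, whose entries have degree at most $(l-1)(p-1)$ in $u$. Apply their sum to the unit vector indexed by $a^0_x$. The coordinates of the result are the required polynomials $s_{x,a}$.
\end{proof}

In the next proof the constraints are added one at a time, as in the algorithm of Bulatov and Dalmau \cite{BD}, and the recursion goes into blocks of linear congruences, as in \cite{Z20}. Lemma \ref{lem:section} lets every step speak about the same hypothetical solution. This is what keeps the nesting of substitutions bounded.

\begin{theorem}\label{thm:linear}
Under \eqref{eq:IH}, the class $\mathsf R(l,k,0)$ is easy for every $k$.
\end{theorem}
\begin{proof}
Let $Q_0\subseteq\Pi$ be the set of primes $p\leq l$ dividing $k-1$. For $Q\subseteq Q_0$, let $\mathsf L(Q)$ consist of the instances in $\mathsf R(l,k,0)$ in which every domain of size $l$ has a homomorphism onto $\Z_p$ for some $p\in Q$. The class $\mathsf L(\emptyset)$ is easy by \eqref{eq:IH}, and $\mathsf L(Q_0)=\mathsf R(l,k,0)$ by Lemma \ref{lem:reversible}(c). So it suffices to show, for $p\in Q$, that $\mathsf L(Q)$ is easy if $\mathsf L(Q\setminus\{p\})$ is.

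Let $\Theta\in\mathsf L(Q)$ be unsatisfiable, with constraints $C_1,\dots,C_N$. Let $\pi_x$ be a homomorphism from $\D_x$ onto $\Z_p$ if there is one, and the zero map otherwise. We use the formulas $[f=j]$ of Section \ref{sec:poly} for these maps. Let $\Theta_i$ be the instance with the same domains and the constraints $C_1,\dots,C_i$, and put $L_i=\pi(\Sol(\Theta_i))$. Compute a list $E_i$ of polynomials of degree at most $1$ with zero set $L_i$. Take $E_0=\{u_x:\pi_x=0\}$, and take $E_i=\{1\}$ if $L_i=\emptyset$. We derive from $\CNF(\Theta)$, one after another, the sets of formulas
\[
\Lambda_i=\{[\ell=0]:\ell\in E_i\}.
\]
The formulas in $\Lambda_0$ are axioms. At the first $i$ with $L_i=\emptyset$ we obtain $[1=0]$, which is refutable. Such an $i$ exists because $L_N=\emptyset$. By (P3), it remains to give a short derivation of $\Lambda_{i+1}$ from $\CNF(\Theta)\cup\Lambda_i$ when $L_i\neq\emptyset$.

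Apply Lemma \ref{lem:section} to $\Theta_i$. Let $J$ be the scope of $C_{i+1}$, let $B=\pr_J\Sol(\Theta_i)$, and put
\[
Y_{x,a}=[s_{x,a}=1],\qquad Y_b=\bigwedge_{x\in J}Y_{x,b_x}\quad(b\in B).
\]
The following formulas express statements that hold at every point of $L_i$. By Lemma \ref{lem:poly}, each has a short derivation from $\Lambda_i$:
\begin{enumerate}
\item[(i)] the clauses of $\CNF(\Theta_i)$ with $Y_{x,a}$ in place of $P_{x,a}$;
\item[(ii)] $Y_{x,a}\to[u_x=\pi_x(a)]$;
\item[(iii)] $\bigvee_{b\in B}Y_b$.
\end{enumerate}
From (ii) and \eqref{eq:value} we also obtain
\begin{enumerate}
\item[(iv)] $\neg P_{x,a}\vee\neg Y_{x,a'}$ whenever $\pi_x(a)\neq\pi_x(a')$.
\end{enumerate}
By (iii) it suffices to derive $Y_b\to[\ell=0]$ for all $b\in B$ and $\ell\in E_{i+1}$.

Fix $b\in B$ and find $w\in\Sol(\Theta_i)$ with $w|_J=b$. Let $\Theta^b$ be the restriction of $\Theta_{i+1}$ to the blocks
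\[
D^b_x=\{c\in D_x:\pi_x(c)=\pi_x(w_x)\}.
\]
These are reversible algebras. If $|D^b_x|=l$, then $D^b_x=D_x$ and $\pi_x=0$, so $\D_x$ maps onto $\Z_{p'}$ for some $p'\in Q\setminus\{p\}$. Thus $\Theta^b\in\mathsf L(Q\setminus\{p\})$.

\emph{Case 1: $\Theta^b$ has a solution $v$.} Let $u\in L_i$ satisfy $s(u)|_J=b$. The tuple $M(v,w,s(u))$ solves $\Theta_i$. Its restriction to $J$ is $M(v|_J,b,b)=v|_J\in C_{i+1}$, so it solves $\Theta_{i+1}$. Its image under $\pi$ is $\pi(v)-\pi(w)+u=u$. Hence $u\in L_{i+1}$. So for every $\ell\in E_{i+1}$ the implication
\[
\bigwedge_{x\in J}\bigl(s_{x,b_x}(u)=1\bigr)\ \to\ \ell(u)=0
\]
holds on $L_i$, and Lemma \ref{lem:poly} gives $Y_b\to[\ell=0]$.

\emph{Case 2: $\Theta^b$ is unsatisfiable.} Then $\CNF(\Theta^b)$ has a short refutation. For $c\in D^b_x$ we substitute for its atom $P_{x,c}$ the formula
\[
Z_{x,c}=\bigvee\{P_{x,a}\wedge Y_{x,a'}:\ a,a'\in D_x,\ M(a,a',w_x)=c\}.
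\]
We check that each substituted clause follows by (P1) from $\CNF(\Theta)$, (i), (iv) and $Y_b$.
\begin{itemize}
\item For each $x$, exactly one atom $P_{x,a_x}$ and exactly one formula $Y_{x,a'_x}$ hold, and $\pi_x(a_x)=\pi_x(a'_x)$ by (iv). So $c_x=M(a_x,a'_x,w_x)$ lies in $D^b_x$, and $Z_{x,c}$ holds exactly for $c=c_x$. This gives the domain clauses.
\item For $j\leq i$, the restrictions of $a$, $a'$ and $w$ to the scope of $C_j$ lie in $C_j$. So does the restriction of $c$, because $M$ preserves $C_j$.
\item By $Y_b$ we have $a'|_J=b=w|_J$. So $c|_J=a|_J\in C_{i+1}$.
\end{itemize}
Each of these inferences involves only the variables of one scope, or a single variable, and has bounded size. By (P2) we obtain $\neg Y_b$, and hence $Y_b\to[\ell=0]$.

The set $B$, the tuples $w$ and the case that applies are computed by Theorem \ref{thm:dichotomy}. The bounds on time and depth do not depend on $i$.
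\end{proof}

\subsection{Retractions}\label{sec:retract}

\begin{theorem}\label{thm:step}
Under \eqref{eq:IH}, the class $\mathsf K(l,k)$ is easy for every $k$.
\end{theorem}
\begin{proof}
We show by induction on $j\leq l$ that $\mathsf R(l,k,j)$ is easy for every $k$. This suffices: by Lemma \ref{lem:special}, replacing $\Omega$ by $\Omega'$ turns an instance in $\mathsf K(l,k)$ into an instance in $\mathsf R(l,k^{l!},l)$ with the same clauses. The case $j=0$ is Theorem \ref{thm:linear}. Let $j\geq1$, and let $\Theta\in\mathsf R(l,k,j)$ be unsatisfiable.

Every instance $(\Theta/\eta)[x=b/\eta(\D_x)]$ lies in $\mathsf N(l,k)$, because a domain of size $l$ in it is isomorphic to some $\D_y$ with $\eta(\D_y)=\Delta$. Suppose that $\Sol(\Theta/\eta)$ is not subdirect. Then for some $x$ the preimage $D'_x$ of $\pr_x\Sol(\Theta/\eta)$ is a proper subuniverse of $D_x$. By Theorem \ref{thm:N} and Lemma \ref{lem:basic}, we can derive the clauses of the instance with $D_x$ restricted to $D'_x$. This instance is again in $\mathsf R(l,k,j)$. We repeat the step, recomputing $\eta$ each time. After at most $l|X|$ steps a domain is empty or $\Sol(\Theta/\eta)$ is subdirect. By (P3) we may therefore assume the latter.

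Take $e$ from Lemma \ref{lem:retraction}. Let $e(\Theta)$ be the instance with domains $e_x(D_x)$, operations $e_x\circ\Omega$ and constraints $e(C)$. The new operations are idempotent WNUs of arity $k$. They preserve $e(C)$, since $e(C)\subseteq C$. For the same reason $e(\Theta)$ is unsatisfiable. Reversible domains have not changed, and all other domains now have size at most $j-1$. So Lemma \ref{lem:special} turns $e(\Theta)$ into an instance in $\mathsf R(l,k^{l!},j-1)$ with the same clauses. By induction these clauses have a short refutation.

Substitute $\bigvee\{P_{x,a}:e_x(a)=c\}$ for each atom $P_{x,c}$ of $\CNF(e(\Theta))$. The substituted clauses follow from $\CNF(\Theta)$ by (P1), and (P2) gives a short refutation of $\CNF(\Theta)$.
\end{proof}

\subsection{The main result}\label{sec:main}

\begin{theorem}[The main result]\label{thm:main}
Let $\A$ be a finite relational structure of finite vocabulary with a WNU polymorphism of arity $m$. Let $\Pi$ be the set of primes $p\leq|A|$ that do not divide $m$. There are a constant $d$ and a polynomial-time algorithm which, given $\X$, outputs either a homomorphism from $\X$ to $\A$ or an $F(\Pi)$-refutation of $HOM(\X,\A)$ of depth at most $d$.
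\end{theorem}
\begin{proof}
Let $l_0=|A|$, and let $r$ be the maximal arity of a relation of $\A$. An unsatisfiable instance in $\mathsf K(1,k)$ has an empty domain or an empty constraint, so $\mathsf K(1,k)$ is easy by (P1). By Theorem \ref{thm:step} and induction on $l$, the class $\mathsf K(l_0,m)$ is easy.

Let $\Omega$ be the given polymorphism, and let $e$ be a retraction of $\A$ onto its core $\mathcal B$. The endomorphism $\alpha(b)=e(\Omega(b,\dots,b))$ of $\mathcal B$ is an automorphism. So $\alpha^{-1}\circ e\circ\Omega$ is an idempotent WNU polymorphism of $\mathcal B$ of arity $m$. Hence $HOM(\X,\mathcal B)=\CNF(\Theta)$ for an instance $\Theta\in\mathsf K(l_0,m)$.

If $\Theta$ is satisfiable, Theorem \ref{thm:dichotomy} finds a solution, which is a homomorphism to $\A$. Otherwise $HOM(\X,\mathcal B)$ has a short refutation. Substituting $\bigvee\{P_{x,a}:e(a)=b\}$ for $P_{x,b}$, we obtain a short refutation of $HOM(\X,\A)$ by (P1) and (P2).
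\end{proof}

Since Frege $p$-simulates $F(\Pi)$ at every fixed depth, we get the following.

\begin{corollary}\label{cor:frege}
For every tractable $\A$, the tautologies $\neg HOM(\X,\A)$ have $p$-time constructible Frege proofs, and hence $p$-time constructible EF proofs.
\end{corollary}

\begin{corollary}
Assume that $\mathrm{NP}\neq\mathrm{coNP}$. For a finite structure $\A$ the following are equivalent:
\begin{enumerate}
\item $\CSP(\A)$ is solvable in polynomial time;
\item the negative instances have $p$-size bounded-depth refutations in $F(\Pi)$ for some finite $\Pi$;
\item the negative instances have $p$-size Frege refutations;
\item the negative instances have $p$-size EF refutations.
\end{enumerate}
\end{corollary}
\begin{proof}
If $\A$ has a WNU polymorphism, all four statements hold. Otherwise $\CSP(\A)$ is NP-complete, and each of them would put it in coNP.
\end{proof}

As in \cite{G1}, an algorithm for $\CSP(\A)$ is \emph{sound} if it rejects only structures that have no homomorphism to $\A$.

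\begin{corollary}\label{cor:V1}
For every tractable $\A$ there is a $p$-time algorithm that decides $\CSP(\A)$ and whose soundness is provable in $V^1$ without additional axioms.
\end{corollary}
\begin{proof}
Run the algorithm of Corollary \ref{cor:frege} with a polynomial clock, and reject exactly when its output is a correct Frege proof of $\neg HOM(\X,\A)$. This decides $\CSP(\A)$. The theory $V^1$ proves that a formula with a Frege proof is true under every assignment \cite{Kra,CN}. It also proves that the graph of a homomorphism satisfies $HOM(\X,\A)$. So it proves that no rejected $\X$ maps homomorphically to $\A$.
\end{proof}

\section{Conclusion notes}

Together with \cite{AO}, Theorem \ref{thm:main} divides finite structures into three classes. Structures of bounded width have $p$-size refutations in bounded-depth Frege. The other tractable structures do not, but they have such refutations once modular counting is allowed. The remaining structures have $p$-size refutations in no proof system, unless $\mathrm{NP}=\mathrm{coNP}$.

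Our argument avoids the three axiom schemes of \cite{G1} and does not prove them. The algorithm in Corollary \ref{cor:V1} calls a dichotomy algorithm as a subroutine and certifies its own negative answers. Whether $V^1$ proves the axioms, or the soundness of Zhuk's algorithm with no certificate attached, remains open. Neither is now needed for the propositional upper bound.

Both the depth of our refutations and the degree of the polynomial bounding their size depend on $\A$. It would be interesting to know whether either can be made independent of $\A$.

\end{document}
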